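\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz-cd}
\usepackage[colorlinks=true,linkcolor=purple,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}

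\begin{document}

\title{K\"ahler threefolds with non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which rationally connected threefolds carry a K\"ahler metric of non-negative Ricci curvature. When the anticanonical bundle is nef but not semiample, the answer is read off from one curve on one surface: the curve must be smooth of genus one, or a cycle of rational curves with unitary normal bundle. As a corollary, the recent classification of compact K\"ahler surfaces with semipositive anticanonical bundle extends to dimension three. We also remove the Diophantine hypothesis from Koike's theorems on blow-ups of $\PP^3$ and of del Pezzo manifolds. The proof uses the canonical bundle formula to control every member of the anticanonical pencil, and a degree bound to pass from convergence on surfaces to convergence on the threefold.
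\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

We study compact K\"ahler manifolds admitting a K\"ahler metric of non-negative Ricci curvature. By Yau's theorem \cite{Yau}, these are the manifolds whose anticanonical bundle is \emph{semipositive}, meaning that it has a smooth Hermitian metric with semipositive curvature. The structure theorem of Campana, Demailly and Peternell \cite{CDP} reduces their classification to the rationally connected case. Dimension two was completed this year by Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ}. Our main theorem treats dimension three.

A semiample line bundle is semipositive, and a semipositive line bundle is nef. The problem therefore concerns smooth projective rationally connected threefolds $X$ for which $-K_X$ is nef but not semiample. Fix such an $X$. We attach two objects to it.
\begin{enumerate}[(1)]
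\item The moving part of $|-K_X|$ is composed with a pencil of surfaces $\{H_t\}_{t\in\PP^1}$, the \emph{anticanonical pencil}.
\item A very general $H_t$ has a unique smooth birational model $S$ such that, on a common resolution, $K_S$ is numerically a positive multiple of $K_X$. We call $S$ the \emph{anticanonical surface}. If $S$ is rational then $|-K_S|$ has a single member.
\end{enumerate}
A line bundle is \emph{unitary} if it has locally constant transition functions of modulus one. The definitions are made precise in Section \ref{sec:statement}.

\begin{maintheorem}\label{thm:A}
The following are equivalent.
\begin{enumerate}[(a)]
\item The bundle $-K_X$ is semipositive.
\item The bundle $-K_S$ is semipositive.
\item The surface $S$ is rational, and its anticanonical curve is either smooth or a cycle of rational curves with unitary normal bundle.
\end{enumerate}
\end{maintheorem}

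Condition (c) involves no arithmetic hypothesis. Together with the structure theorem, it decides the existence problem for every compact K\"ahler threefold.

\begin{maincorollary}\label{cor:B}
A compact K\"ahler threefold $X$ has a K\"ahler metric of non-negative Ricci curvature if and only if one of the following holds.
\begin{enumerate}[(1)]
\item It is rationally connected and $-K_X$ is semiample.
\item It is rationally connected, $-K_X$ is nef but not semiample, and (c) holds.
\item It is a free quotient $(M\times W)/\Gamma$. Here $M$ is a complete simply connected Ricci-flat K\"ahler manifold of positive dimension, and $W$ is a point, $\PP^1$, or a rational surface with $-K_W$ semipositive. The group $\Gamma$ acts diagonally, by holomorphic isometries on $M$ and through a compact subgroup of $\Aut(W)$ on $W$.
\end{enumerate}
\end{maincorollary}

We do not enumerate the threefolds in (1), which include all weak Fano threefolds.

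The analytic part of the argument works in any dimension. Let $V$ be a \emph{del Pezzo manifold} of dimension $n\geq 3$, so that $-K_V=(n-1)L_V$ with $L_V$ ample. Let $Z\subset V$ be the zero scheme of $n-1$ sections of $L_V$, and assume that $Z$ is a smooth curve or a cycle of rational curves. Choose distinct smooth points $p_1,\dots,p_d$ of $Z$ such that
\[
N=L_V|_Z\otimes\cO_Z(-p_1-\dots-p_d)
\]
has degree zero on each component.

\begin{maintheorem}\label{thm:C}
The blow-up of $V$ at $p_1,\dots,p_d$ has semipositive anticanonical bundle if and only if $N$ is unitary. This is always so when $Z$ is smooth. In particular, the blow-up of $\PP^3$ at any eight distinct points of a smooth elliptic quartic has a K\"ahler metric of non-negative Ricci curvature.
\end{maintheorem}

\subsection{Semipositivity and small divisors}
Demailly, Peternell and Schneider \cite{DPS96} asked whether a nef anticanonical bundle on a rationally connected manifold must be semipositive. They singled out the blow-up of $\PP^2$ at nine points of a smooth cubic. The natural approach is to prove that $-K$ is unitary on a neighbourhood of the cubic. This can be done formally, but the $j$th step divides by the distance from $N^j$ to the trivial bundle, where $N$ is the normal bundle. Ueda \cite{Ueda} proved convergence when $N$ is Diophantine, and Brunella \cite{Brunella} deduced semipositivity in that case. Koike \cite{Koike17} extended the theory to cycles of rational curves, and found that a non-unitary normal bundle obstructs semipositivity.

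For nine points on a smooth cubic, the Diophantine condition was removed in \cite{CFSTZ}. The small divisors remain visible elsewhere: Filip and Tosatti \cite{FT} show that the cubic need not have a holomorphic tubular neighbourhood, even when $N$ is not torsion.

\subsection{Relationship to earlier work}
Three lines of work meet in Theorem \ref{thm:A}.
\[
\begin{tikzcd}
 & \text{\cite{CFSTZ}} \arrow[d, "(1)", no head] & \\
\text{\cite{Koike15,Koike20}} \arrow[r, "(2)", no head] & \text{This paper} \arrow[r, "(3)", no head] & \text{\cite{BP,Xie}}
\end{tikzcd}
\]
\begin{enumerate}[(1)]
\item The theorem of Chen, Filip, Sun, Tosatti and Zhang on smooth cubics is an input to our proof, recalled as Theorem \ref{thm:CFSTZ}. We use only its statement, and need no information on how their metrics vary in a family. The other facts we need about surfaces are proved below for completeness, with no claim of novelty.
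\item Koike developed Ueda's theory in higher codimension. He obtained semipositivity for eight point blow-ups of $\PP^3$, and for blow-ups of del Pezzo manifolds of degree one, when $Z$ is smooth and $N$ is torsion or Diophantine. Theorem \ref{thm:C} removes this restriction.
\item The algebraic geometry of threefolds with nef anticanonical bundle is due to Bauer and Peternell, and to Xie in the case that concerns us. The pencil and the reduction by flops in Section \ref{sec:flops} come from this work, as does the dichotomy between a half-anticanonical pencil and a fibration. We rederive the dichotomy under our hypotheses, since we also need to control the special members of the pencil.
\end{enumerate}

\subsection{Proof strategy: canonical bundle formula and degree bounds}
Necessity of (b) follows by restricting a metric to a surface. The converse has three steps.

First, after flops we blow up the base curve of the pencil. This gives a fibration $Y\to\PP^1$ with a relative anticanonical divisor $\Delta$. Riemann--Roch forces the moving part of $|-K_X|$ to consist of at least two members of the pencil. In the canonical bundle formula this leaves no room for a discriminant, so \emph{every} fibre of $\Delta$ is nodal. It follows that the normal bundles of these fibres are constant.

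Secondly, this constancy implies that a twist of $\cO_Y(\Delta)$ is unitary on the formal neighbourhood of $\Delta$. By the surface case, the resulting formal section converges on each general fibre, although with no control on the radius.

Finally, the $j$th Taylor coefficient of this section is meromorphic on $\Delta$ with poles of order $O(j)$. An exponential bound on one open set, supplied by Baire's theorem, therefore spreads over the whole of a component of $\Delta$. This use of degree bounds goes back to Hartogs and Lelong, see \cite{LM}. It was applied to small divisors by Ilyashenko and P\'erez-Marco, see \cite{PM}.

\begin{example}
Let $e_0,\dots,e_3$ be the standard basis of $\CC^4$, indexed modulo four. The curve $Z=\{x_0x_2=x_1x_3=0\}\subset\PP^3$ is a cycle of four lines. Blow up the eight points $[e_i+a_ie_{i+1}]$ and $[e_i+b_ie_{i+1}]$, where $a_i\neq b_i$ lie in $\CC^\star$. The anticanonical bundle is always nef. The class of $N$ in $\Pic^0(Z)\cong\CC^\star$ is $\prod_i a_ib_i$. Thus a K\"ahler metric of non-negative Ricci curvature exists exactly when $\prod_i|a_ib_i|=1$.
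\end{example}

\subsection{Further directions}
In dimension three the fibres of the Iitaka fibration of a nef, non-semiample anticanonical bundle are surfaces. From dimension four they can be larger, as the product of two nine point blow-ups shows. Proposition \ref{prop:family} applies over a base of any dimension, but the larger fibres will need a new idea.

\section{Unitary line bundles}\label{sec:unitary}
This section collects the facts about metrics and surfaces which are used later. We work over $\CC$ and write $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

\subsection{First definitions}
On a manifold, a line bundle is unitary if and only if it has a Hermitian metric of zero curvature. It is \emph{unitary near} a compact analytic set $B$ if it is unitary on some neighbourhood of $B$. Recall that $B$ has arbitrarily small neighbourhoods which deformation retract onto it. By the $\partial\bar\partial$-lemma, semipositivity of a line bundle on a projective manifold depends only on the ray spanned by its first Chern class.

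A \emph{semistable genus one curve} is a connected projective nodal curve $Z$ with trivial dualising sheaf. It is either smooth or a \emph{cycle} of rational curves, possibly irreducible. The line bundles of degree zero on each component form the group
\[
\Pic^0(Z)=H^1(Z,\cO_Z)/H^1(Z,\ZZ).
\]
A non-trivial element of this group has no cohomology. The unitary bundles form the subgroup $H^1(Z,\RR)/H^1(Z,\ZZ)$, so a unitary bundle determines its local system. This subgroup is everything when $Z$ is smooth, and is the unit circle in $\CC^\star$ when $Z$ is a cycle.

\begin{definition}
An \emph{anticanonical pair} $(S,Z)$ consists of a smooth projective rational surface $S$ and a semistable genus one curve $Z\in|-K_S|$ whose normal bundle $N=\cO_Z(Z)$ lies in $\Pic^0(Z)$.
\end{definition}

\begin{lemma}\label{lem:torsion}
If the normal bundle of an anticanonical pair has finite order $m$, then $h^0(S,mZ)\geq 2$.
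\end{lemma}
\begin{proof}
Use the sequences $0\to\cO_S((j-1)Z)\to\cO_S(jZ)\to N^j\to0$. Starting from $H^1(S,\cO_S)=0$, they give $H^1(S,jZ)=0$ for $0\leq j<m$. Hence the non-zero section of $N^m$ lifts.
\end{proof}

\subsection{Metrics near the base locus}
The first lemma is the gluing argument of Brunella \cite{Brunella}.

\begin{lemma}\label{lem:glue}
A line bundle $L$ on a compact manifold is semipositive if it has a smooth semipositive metric on a neighbourhood of the base locus of $|L|$.
\end{lemma}
\begin{proof}
Let $\psi$ be the weight of this metric and put $\psi'=\log\sum|s_i|^2$, for a basis $s_i$ of $H^0(L)$. Choose a relatively compact open neighbourhood $U$ of the base locus inside the domain of $\psi$. For large $C$ we have $\psi'>\psi-C+2$ near $\partial U$. The regularised maximum of $\psi-C$ and $\psi'$ is smooth and plurisubharmonic on $U$, and it extends by $\psi'$.
\end{proof}

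\begin{lemma}\label{lem:extend}
A line bundle on a manifold is unitary if it is unitary off an analytic subset of codimension at least two.
\end{lemma}
\begin{proof}
The local weights of a metric of zero curvature are pluriharmonic, and so extend across such a subset.
\end{proof}

For a smooth curve the next statement is due to Koike \cite{Koike21}, and the first half of the proof is his.

\begin{lemma}\label{lem:converse}
Let $G\neq0$ be an effective divisor with $G^2=0$ on a smooth projective surface $S$. If $\cO_S(G)$ is semipositive, then it is unitary near $G$.
\end{lemma}
\begin{proof}
Fix a metric with curvature $\theta\geq0$. Let $\sigma$ be the canonical section and set $\varphi=-\log\|\sigma\|^2$. The smooth form $\theta'=\theta+dd^c\log(1+\|\sigma\|^2)$ is given off $G$ by
\[
\theta'=\chi'(\varphi)\,\theta+\chi''(\varphi)\,\tfrac{i}{2\pi}\partial\varphi\wedge\bar\partial\varphi,\qquad \chi(r)=\log(1+e^r).
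\]
It is semipositive and $\int\theta\wedge\theta'=G^2=0$. Therefore $\theta\wedge\partial\varphi\wedge\bar\partial\varphi=0$ pointwise. As $\theta\geq0$, it is a multiple of $i\partial\varphi\wedge\bar\partial\varphi$ wherever $d\varphi\neq0$. We deduce $d\varphi\wedge\theta'=0$.

Choose a smooth compactly supported function $\beta\geq0$ on $\RR$ such that $\eta=\beta(\varphi)\theta'$ is not zero. Then $\eta$ is closed, semipositive and zero near $G$. Its class is non-zero, with $[\eta]^2\geq0$ and $[\eta]\cdot G=0$. By the Hodge index theorem $[\eta]=\lambda[G]$ for some $\lambda>0$. Thus $\eta/\lambda$ is the curvature of a metric on $\cO_S(G)$.
\end{proof}

\subsection{Anticanonical pairs}

\begin{theorem}[{\cite{CFSTZ}}]\label{thm:CFSTZ}
Let $S$ be obtained from $\PP^2$ by nine successive blow-ups, each centred at a point of the strict transform of a fixed smooth cubic. Then $-K_S$ is semipositive.
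\end{theorem}

We also need the case of a cycle. The argument below attaches a linear difference equation to each point of $S$, in the spirit of Rains \cite{Rains}, and applies the cone method of Ruelle \cite{Ruelle}.

\begin{proposition}\label{prop:surface}
Let $(S,Z)$ be an anticanonical pair whose normal bundle $N$ is unitary and not torsion. Then $\cO_S(Z)$ is unitary near $Z$.
\end{proposition}
\begin{proof}
Suppose $Z$ is smooth. As $-K_S$ is nef, no smooth rational curve on $S$ has square below $-2$. So $S$ is an eightfold blow-up of $\mathbb F_0$, $\mathbb F_1$ or $\mathbb F_2$, in the last case away from the negative section. It therefore dominates $\PP^2$. The image of $Z$ is a smooth cubic, and each centre lies on its strict transform. Now apply Theorem \ref{thm:CFSTZ} and Lemma \ref{lem:converse}.

Suppose $Z$ is a cycle. Choose a morphism $S\to\PP^1$ with general fibre $\PP^1$, and a line bundle $M$ of degree one on the fibres. Write $C_y$ for the fibre through $y$. Let $Z^\circ\cong\CC^\star$ be the complement of the nodes in a component of $Z$ which dominates $\PP^1$. The rule $\cO_Z(\tau y)\cong\cO_Z(y)\otimes N$ defines an irrational rotation $\tau$ of $Z^\circ$. For all but finitely many $y\in Z^\circ$, the fibre $C_y$ is smooth, differs from $C_{\tau y}$, and meets $Z$ transversally at two smooth points $y$ and $\bar y$. Fix a $\tau$-invariant annulus of such points, and a $\tau$-invariant circle $\mathbb T$ inside it.

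The rank two bundles
\[
V_y=\ker\big(H^0(C_y,M)\otimes\cO_S\to M|_{C_y}\big)
\]
form a holomorphic family over the annulus. Evaluation at $y$ and $\bar y$ gives a splitting
\begin{equation}\label{eq:split}
V_y|_Z\cong\cO_Z(-y)\oplus\cO_Z(-\bar y).
\end{equation}
By construction $V_{\tau y}$ has no cohomology. It is trivial near $C_y$, so $\Ext^i(M|_{C_y},V_{\tau y})=H^{i-1}(\PP^1,\cO(-1))^{\oplus2}=0$. Consequently $\Ext^i(V_y,V_{\tau y})=0$ for all $i$, and restriction
\[
\Hom(V_y,V_{\tau y}(Z))\to\Hom(V_y|_Z,V_{\tau y}|_Z\otimes N)
\]
is bijective. We obtain $\Phi_y\colon V_y\to V_{\tau y}(Z)$ which on $Z$ kills the second summand of \eqref{eq:split} and maps the first isomorphically to the summand $\cO_Z(-\tau y)\otimes N$. It is unique up to a scalar. Line bundles on an annulus are trivial, so we may take $\Phi_y$ holomorphic in $y$.

Fix a smooth Hermitian metric on the family $V$. Extend \eqref{eq:split} to a continuous splitting over $\mathbb T\times U$, where $U$ is a neighbourhood of $Z$. As $x$ approaches $Z$, the top left entry of $\Phi_y(x)$ stays bounded away from zero and the other entries tend to zero, uniformly in $y$. Shrink $U$ so that $\Phi_y(x)$ maps the cone $\{\|v_2\|\leq\|v_1\|\}$ into the corresponding cone over $\tau y$, kills no non-zero vector in it, and contracts differences of slopes by a factor of two.

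For any lines $\ell_m$ in the cones over $(\tau^{-m}y,x)$, the lines $\Phi_{\tau^{-1}y}(x)\cdots\Phi_{\tau^{-m}y}(x)\ell_m$ now converge uniformly. The limit $\ell_y(x)$ is independent of the choices and continuous in $(y,x)$. By compactness of $\mathbb T$, the $\ell_m$ may be chosen holomorphic in $x$ on a fixed neighbourhood of any given point. Thus $\ell_y$ is a holomorphic line bundle on $U$, and $\Phi_y$ gives an isomorphism
\[
\cO_U(Z)\cong\ell_y\otimes\ell_{\tau y}^{-1}.
\]
If $\omega_y$ is the curvature of $\ell_y$, this defines a metric on $\cO_U(Z)$ with curvature $\omega_y-\omega_{\tau y}$. Average the weights of these metrics against the rotation invariant probability measure on $\mathbb T$. The resulting metric has zero curvature.
\end{proof}

\section{Precise statement of the main theorem}\label{sec:statement}
In this section and the next, $X$ is a smooth projective rationally connected threefold and $D=-K_X$ is nef but not semiample. We write $\kappa$ and $\nu$ for the Iitaka dimension and the numerical dimension.

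\subsection{The anticanonical pencil}\label{sec:pencil}
We begin from two known results.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}[(1)]
\item (Bauer--Peternell \cite{BP}.) A smooth projective rationally connected threefold with $-K$ nef has $\kappa(-K)\geq1$.
\item (Kawamata \cite[Theorem 6.1]{Kawamata85}.) On a projective manifold, if $-K$ is nef and $\kappa(-K)=\nu(-K)$ then $-K$ is semiample.
\end{enumerate}
\end{theorem}

Since $\kappa\leq\nu$, with equality when $\nu=3$, we have $\kappa(D)=1$ and $\nu(D)=2$. Kawamata--Viehweg vanishing for the nef divisor $2D$ gives $H^i(X,D)=0$ for $i\geq2$. By Riemann--Roch, $h^0(X,D)\geq\chi(X,D)=3$. Thus $|D|$ is composed with a pencil, which is rational because $H^1(X,\cO_X)=0$. We may write
\[
D\sim A+kH,\qquad k\geq2,
\]
where $A$ is the fixed divisor and $H$ moves in a pencil $\{H_t\}$ with integral general member. Let $Z=H_0\cap H_\infty$ be the base scheme of the pencil, so that $B=A\cup Z$ is the base locus of $|D|$. From $D^3=0$ and nefness we obtain
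\begin{equation}\label{eq:num1}
D^2\cdot A=D^2\cdot H=0.
\end{equation}

Choose a log resolution $\mu\colon X'\to X$ of $A$ and the ideal of $Z$ which is an isomorphism off $B$. The pencil becomes a morphism $X'\to\PP^1$ with fibres $F_t$, and this is the Iitaka fibration of $D$. Write $\mu^\star H_t=F_t+E'$ and $K_{X'}=\mu^\star K_X+R$. Put
\[
\Delta'=\mu^\star A+kE'-R,\qquad\text{so that}\qquad K_{X'}+\Delta'\sim-kF_t.
\]

Take $t$ very general, that is, outside a countable subset of $\PP^1$. Then $F_t$ is smooth and transverse to the strata of $\mu^{-1}(B)$. The effective divisor
\[
G=(\mu^\star A+kE')|_{F_t}\sim\mu^\star D|_{F_t}
\]
is nef, has $G^2=0$ by \eqref{eq:num1}, and has $\kappa(G)=0$ by \cite[Theorem 2.1.33]{Laz}. The anticanonical divisor $\Delta'|_{F_t}$, which need not be effective, is supported on $G$.

We note that $G\neq0$. Otherwise, on a general very ample surface $T\subset X$ we would have $D|_T\cdot H|_T=0$, while $(D|_T)^2>0$ and $(H|_T)^2\geq0$. This contradicts the Hodge index theorem.

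\subsection{The anticanonical surface}
The divisor $G$ has degree zero on each of its components. Successively contract $(-1)$-curves in its support until none remain. We obtain $\rho\colon F_t\to S$ with $G=\rho^\star G_S$. Set $\Delta_S=\rho_\star(\Delta'|_{F_t})$. This is an anticanonical divisor supported on $G_S$, and $(F_t,\Delta'|_{F_t})$ is the crepant pullback of $(S,\Delta_S)$. Write $G_S=\sum_iG_i$ for the decomposition into connected components.

\begin{proposition}\label{prop:S}
\leavevmode
\begin{enumerate}[(1)]
\item The class $K_S$ has degree zero on each component of $G_S$, and $\Delta_S$ is a rational combination of the $G_i$.
\item We have $-K_S\equiv cG_S$ for some $c>0$.
\item The surface $S$ is the only smooth projective model of $H_t$ whose canonical class is numerically a positive multiple of $K_X$ on a common resolution.
\end{enumerate}
\end{proposition}
\begin{proof}
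By Zariski's lemma, the intersection form on the components of $G_i$ is negative semidefinite with kernel $\QQ G_i$. Also $K_S\cdot G_i=-\Delta_S\cdot G_i=0$. If $G_i$ is reducible then each of its components $C$ has $C^2<0$ and is not a $(-1)$-curve, so $K_S\cdot C\geq0$. Part (1) follows.

The $G_i$ are numerically proportional by the Hodge index theorem, so $-K_S\equiv cG_S$ for some $c\in\QQ$. The Gorenstein surface $H_t$ has the effective anticanonical divisor $(A+(k-1)H_s)|_{H_t}$ for $s\neq t$, which is non-zero because $G\neq0$. Its resolutions therefore have Kodaira dimension $-\infty$. Hence $K_S$ is not nef and $c>0$.

Let $S'$ be another model as in (3). On a common resolution $\Sigma$ we have
\[
K_\Sigma\equiv-cG+Q\equiv-c'G+Q',
\]
where $Q,Q'$ are effective with supports the two exceptional loci. By symmetry assume $c\geq c'$. Intersecting with the pullback of an ample class on $S$ shows that $c=c'$ and that $Q'$ is exceptional over $S$. Exchanging the roles, $Q$ is exceptional over $S'$. Thus $S\cong S'$.
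\end{proof}

\subsection{Main theorem}
The surface $S$ is the anticanonical surface of the introduction. Our task is to prove the following.

\begin{theorem}[Theorem \ref{thm:A}]
For any very general $t$, the following are equivalent.
\begin{enumerate}[(a)]
\item The bundle $-K_X$ is semipositive.
\item The bundle $-K_S$ is semipositive.
\item The surface $S$ is rational, and its anticanonical curve is a semistable genus one curve with unitary normal bundle.
\end{enumerate}
\end{theorem}

\section{Flops and fibrations}\label{sec:fibration}
Throughout this section we assume that (b) or (c) holds for one very general $t$. We show that this single surface controls every member of the pencil.

\subsection{The anticanonical curve}

\begin{lemma}\label{lem:curve}
The divisor $\Delta_S$ is a reduced nodal curve, and is the only member of $|-K_S|$. Either (c) holds or $\Delta_S$ is disconnected.
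\end{lemma}
\begin{proof}
Since $K_S^2=0$ and $S$ has Kodaira dimension $-\infty$, it is rational or a $\PP^1$-bundle over an elliptic curve.

Suppose $S$ is rational. Two disjoint numerically proportional effective divisors would have multiples spanning a pencil. As $\kappa(G_S)=0$, the divisor $G_S$ is connected. So $\Delta_S=cG_S$ is effective, and it is the only member of $|-K_S|$. If (c) holds we are done.

If (b) holds, then $\cO_S(G_S)$ is unitary near $G_S$ by Lemma \ref{lem:converse}. By Proposition \ref{prop:S}(1), $G_S$ is a multiple of one of the configurations in Kodaira's list of elliptic fibres \cite{Mumford}. So either its support is simply connected, or it is a multiple of a semistable genus one curve. In the first case $G_S$ is the divisor of a holomorphic function $g$ on a neighbourhood. The polar parts $g^{-1},\dots,g^{-m}$ are independent sections of $\cO_S(mG_S)/\cO_S$, and they lift because $H^1(S,\cO_S)=0$. This contradicts $\kappa(G_S)=0$. In the second case, intersecting with a $(-1)$-curve shows that $\Delta_S$ is reduced. A root of a metric of zero curvature has zero curvature, so the normal bundle of $\Delta_S$ is unitary. Thus (c) holds.

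Suppose $S$ is ruled over an elliptic curve, so that (b) holds. As $-K_S$ is nef, the underlying rank two bundle is semistable. Up to twist it is stable of odd degree, or the non-split self-extension of $\cO$, or $\cO\oplus N$ with $\deg N=0$ \cite{Atiyah}. In the first case, and in the third when $N$ is torsion, $-K_S$ is semiample. Then $G_S$ is a rational combination of fibres of an elliptic fibration, contradicting $\kappa(G_S)=0$. In the second case $-K_S$ is not semipositive \cite[Example 1.7]{DPS94}.

There remains $\cO\oplus N$ with $N$ not torsion. Here $-K_S\sim C_1+C_2$ for the two disjoint sections. Any other curve of anticanonical degree zero would miss both sections, and $N$ would become trivial on it, which is impossible. So $\Delta_S$ and all members of $|-K_S|$ are supported on $C_1\cup C_2$. The classes of $C_1,C_2$ are linearly independent in $\Pic(S)$, since $C_1-C_2$ is the pullback of $N^{\pm1}$. Hence all these divisors equal $C_1+C_2$.
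\end{proof}

\subsection{Making the pencil nef}\label{sec:flops}

\begin{lemma}\label{lem:flop}
After finitely many flops we reach a smooth projective threefold on which $H$ is nef. At each step the flopping curves lie in $Z$. The flopped curves $C^+$ lie in the transform of $A$, and satisfy $D\cdot C^+=0$ and $H\cdot C^+>0$.
\end{lemma}
\begin{proof}
A smooth threefold has no small $K$-negative extremal contraction. So $H$, which has no fixed component, is non-negative on every $K_X$-negative extremal ray. If $H$ is not nef, the cone theorem shows that it is negative on an extremal ray of the face $\{K_X=0\}$ of the cone of curves. This ray is negative for the klt pair $(X,\epsilon H_t)$, so it can be contracted. The contracted curves lie in $Z$, so the contraction is small. Its flop exists and is smooth, and a sequence of such flops terminates \cite[Chapter 6]{KM}. A flopped curve has $D\cdot C^+=0<H\cdot C^+$, and hence $A\cdot C^+<0$.
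\end{proof}

A flop is an isomorphism in codimension one, and the two canonical classes agree on a common resolution. It therefore preserves our hypotheses on $D$ and the decomposition $D\sim A+kH$. By Proposition \ref{prop:S}(3) it also preserves $S$.

\emph{For the remainder of this section we assume that $H$ is nef.} Substitute $A+kH$ for one factor of $D$ in $D^2\cdot H=0$. Both terms are non-negative, so both vanish. Repeating this with $D\cdot H^2=0$ gives
\begin{equation}\label{eq:num2}
D\cdot H\cdot A=D\cdot H^2=A\cdot H^2=H^3=0.
\end{equation}

\subsection{The canonical bundle formula}
We use the semipositivity of the moduli part, which goes back to Kawamata and Ambro. The log canonical case is in \cite{Kollar,FG}. Over $\PP^1$ it reads as follows.

\begin{theorem}\label{thm:cbf}
Let $X'\to\PP^1$ be a surjective morphism from a projective manifold, with connected fibres $F_s$. Let $\Delta'$ be a divisor with simple normal crossings support such that $K_{X'}+\Delta'\sim-kF_s$. Suppose that on a general fibre the coefficients of $\Delta'$ are at most one, and that its negative part $\Delta'_-$ satisfies $h^0(F_s,\Delta'_-|_{F_s})=1$. Let $c_s$ be the largest real number for which $(X',\Delta'+c_sF_s)$ is sub-log canonical along $F_s$. Then
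\[
k+\sum_{s\in\PP^1}(1-c_s)\leq2.
\]
\end{theorem}

\begin{lemma}\label{lem:lc}
We have $k=2$, and $(X,A+H_r+H_s)$ is log canonical for all $r\neq s$.
\end{lemma}
\begin{proof}
The pair $(S,\Delta_S)$ is log canonical by Lemma \ref{lem:curve}, so the coefficients of $\Delta'|_{F_t}$ are at most one. Its negative part is supported on $G$, and $\kappa(G)=0$. Hence Theorem \ref{thm:cbf} applies.

For every $s$, the strict transform of a component of $H_s$ lies in $F_s$ and has non-negative coefficient in $\Delta'$. Thus $c_s\leq1$. As $k\geq2$, we must have $k=2$ and $c_s=1$ for all $s$. It remains to observe that $(X',\Delta'+F_r+F_s)$ is the crepant pullback of $(X,A+H_r+H_s)$.
\end{proof}

\subsection{A family of genus one curves}
Consider the blow-up of $X$ along $Z$,
\[
Y=\{(x,s):x\in H_s\}\subset X\times\PP^1,
\]
with projections $p\colon Y\to X$ and $f\colon Y\to\PP^1$. The fibres of $f$ are $Y_s\cong H_s$. The exceptional divisor $E=Z\times\PP^1$ is Cartier, and we set $\Delta=p^\star A+E$. Since $k=2$, adjunction gives
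\begin{equation}\label{eq:omega}
\omega_Y\cong\cO_Y(-\Delta)\otimes f^\star\cO(-2).
\end{equation}

\begin{proposition}\label{prop:structure}
\leavevmode
\begin{enumerate}[(1)]
\item The morphism $\Delta\to\PP^1$ is flat with trivial relative dualising sheaf. Every fibre $\Delta_s$ is a semistable genus one curve, and $N_s=\cO_Y(\Delta)|_{\Delta_s}$ lies in $\Pic^0(\Delta_s)$.
\item Exactly one of $A$ and $Z$ is empty.
\item For general $s$ the pair $(Y_s,\Delta_s)$ is an anticanonical pair. Moreover $S\cong Y_t$ and (c) holds.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:lc}, the divisor $A+H_r+H_s$ has multiplicity at most two along any curve. So $A$ contains no component of $Z$, and each $H_s$ is smooth at the generic points of $Z$. Thus the hypersurface $Y$ is smooth in codimension one, hence normal. The crepant pullback of $(Y,\Delta+Y_s)$ is $(X',\Delta'+F_s)$, so this pair is log canonical for every $s$. In particular $\Delta$ has no vertical component and is flat over $\PP^1$. Its relative dualising sheaf is trivial by \eqref{eq:omega}.

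If two Cartier divisors through a point of a normal Gorenstein surface form a log canonical pair, then the point is smooth and the divisors are transverse. Applied at the generic points of $\Delta_s=\Delta\cap Y_s$, this shows that $\Delta_s$ is generically reduced. It is Cohen--Macaulay, so it is reduced. An intersection of log canonical centres is a union of such centres, and any such union is seminormal \cite[Theorem 9.1]{Fujino}. Hence $\Delta_s$ is a seminormal Gorenstein curve, that is, a nodal curve.

We next prove that the fibres are connected. They are reduced, so the Stein factorisation of $\Delta\to\PP^1$ is \'etale over $\PP^1$, and is therefore trivial. Each connected component of $\Delta$ thus has connected fibres. By duality it has $R^1f_\star\cO\cong\cO_{\PP^1}$, and so contributes one to $h^1(\Delta,\cO_\Delta)$. On the other hand the ideal sheaf $\cO(-H)\boxtimes\cO(-1)$ of $Y$ has no cohomology, so $H^1(Y,\cO_Y)=0$. Serre duality and \eqref{eq:omega} give
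\[
h^1(\Delta,\cO_\Delta)\leq h^2(Y,\cO_Y(-\Delta))=h^1(Y,f^\star\cO(-2))=1.
\]
The last equality follows by viewing $f^\star\cO(-2)$ as the ideal of two integral fibres. Hence $\Delta$ and all its fibres are connected.

As a cycle on $X$, the curve $\Delta_s$ has class $H\cdot(A+H)$. By \eqref{eq:num2}, the nef divisors $D$ and $H$ have degree zero on each of its components. Since $N_s$ is the restriction of $D-H$, we have proved (1).

The divisor $A$ contains no component of $Z$ and $A\cdot H^2=0$, so $A\cap Z=\emptyset$. As $\Delta$ is connected and non-empty, (2) follows.

If $Z$ is empty, the general $Y_s$ is smooth. If $A$ is empty then $Z\cong\Delta_s$ is nodal. In that case all members of the pencil are smooth at the smooth points of $Z$, and exactly one is singular at each node. By Bertini's theorem the general $Y_s$ is again smooth. Its anticanonical class is the restriction of $D$ in the first case and of $\frac12D$ in the second. So $S\cong Y_t$ by Proposition \ref{prop:S}(3). This surface has the connected anticanonical curve $\Delta_t$, and (c) holds by Lemma \ref{lem:curve}. The other smooth fibres are deformations of $S$, so they are rational.
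\end{proof}

\subsection{Constancy of the normal bundle}

\begin{proposition}\label{prop:normal}
There are a unitary line bundle $\cU$ on $\Delta$ and an integer $a$ such that
\[
\cO_\Delta(\Delta)\cong\cU\otimes f^\star\cO(a).
\]
No $N_s$ is torsion.
\end{proposition}
\begin{proof}
In this proof direct images are taken along $\Delta\to\PP^1$. Suppose some fibre is smooth. Then the minimal resolution of $\Delta$ is an elliptic surface with trivial relative canonical bundle. By Noether's formula its Euler characteristic is zero, so all fibres are smooth. Thus the first Betti number of $\Delta_s$ is constant in every case.

In a family of nodal curves the specialisation maps on $H^1(-,\ZZ)$ are injective with torsion free cokernel. Hence $R^1f_\star\ZZ$ is locally constant, and so equal to a constant sheaf $\Lambda$.

The bundle $\cO_\Delta(\Delta)$ has degree zero on all components of fibres. By the exponential sequence it defines a section of $R^1f_\star\cO/\Lambda$. Since $H^1(\PP^1,\Lambda)=0$, this lifts to
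\[
\xi\in H^0(\PP^1,R^1f_\star\cO)\cong\CC.
\]
This space restricts isomorphically to each $H^1(\Delta_s,\cO)$. So $N_s$ is torsion exactly when $\xi\in\Lambda_\QQ$, and unitary exactly when $\xi\in\Lambda_\RR$. Neither condition depends on $s$. Now $N_t$ is unitary by (c). It is not torsion, by Lemma \ref{lem:torsion} and $\kappa(G)=0$.

The map $H^2(\PP^1,\RR)\to H^2(\Delta,\RR)$ is injective, since $\Delta$ contains a horizontal curve. By the Leray spectral sequence, $\xi\in\Lambda_\RR$ comes from a class in $H^1(\Delta,\RR)$. Let $\cU$ be its exponential. Then $\cO_\Delta(\Delta)\otimes\cU^{-1}$ is trivial locally over $\PP^1$, so it is a pullback.
\end{proof}

\section{Formal sections and convergence}\label{sec:convergence}
This section holds in every dimension and is independent of Sections \ref{sec:statement} and \ref{sec:fibration}.

\subsection{Propagating convergence}
Let $Y$ be a Cohen--Macaulay projective variety and $\Delta\subset Y$ a reduced Cartier divisor. Let $P=L\otimes\cU$, where $L$ is a line bundle on $Y$ and $\cU$ is a unitary line bundle on an analytic neighbourhood of $\Delta$. A \emph{formal section} $\hat e$ of $P$ is a compatible system of holomorphic sections of $P|_{j\Delta}$ for $j\geq1$. It \emph{converges at} $y\in\Delta$ if near $y$ it is induced by a holomorphic section of $P$. This is an open condition on $y$, and the germ of the section is unique. A formal section which converges everywhere therefore comes from a section on a neighbourhood of $\Delta$.

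\begin{lemma}\label{lem:propagate}
If $\hat e$ converges at some point of each irreducible component of $\Delta$, then it converges at every point of $\Delta$.
\end{lemma}
\begin{proof}
\emph{Smooth points.} Let $y$ be a smooth point of $\Delta$, lying on the component $\Delta_1$. Choose a section $s$ of an ample line bundle $Q$ such that $W=\{s\neq0\}$ is a small affine neighbourhood of $y$. We require that $W$ is smooth, that $L$ has a frame $m$ on $W$, and that there are \'etale coordinates $(\sigma,z)$ on $W$ with $\Delta\cap W=\Delta_1\cap W=\{\sigma=0\}$. Put $\partial=\partial/\partial\sigma$. Since $\cU$ has locally constant transition functions, the Taylor coefficients
\[
c_j=\frac1{j!}\,\partial^j(\hat e/m)\Big|_{\sigma=0}
\]
are holomorphic sections of $\cU$ on $\Delta_1\cap W$. Convergence at a point of $\Delta_1\cap W$ is equivalent to a bound $|c_j|\leq C^{j+1}$ near that point.

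Cover $Y$ by finitely many affine charts on which $Q$ and $L$ are trivial. There is an integer $r$ such that, on each chart, $s^r\partial$ is a regular derivation and $s^r/m$ is a regular function. For a holomorphic function $g$ we have
\[
\partial\left(\frac{g}{s^l}\right)=\frac{s\cdot(s^r\partial g)-l\,g\cdot(s^r\partial s)}{s^{l+r+1}}.
\]
Near any point of $\Delta_1$, we may compute $c_j$ from a holomorphic section agreeing with $\hat e$ on $(j+1)\Delta$. It follows that $b_j=s^{(r+1)(j+1)}c_j$ is a bounded section of $Q^{(r+1)(j+1)}\otimes\cU$. It extends holomorphically to a resolution $\widetilde\Delta_1$ of $\Delta_1$.

Fix a smooth metric on the pullback of $Q$ to $\widetilde\Delta_1$, with curvature $\omega$. As $\cU$ is unitary, the function $v_j=\frac1{j+1}\log\|b_j\|^2$ is identically $-\infty$ or satisfies $dd^cv_j\geq-(r+1)\omega$. On a compact connected manifold, the quasi-plurisubharmonic functions satisfying this inequality and having supremum zero are bounded in $L^1$. So for each non-empty open set $O$ there is a constant $C_O$, independent of $j$, with
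\[
\sup_{\widetilde\Delta_1}v_j\leq\sup_Ov_j+C_O.
\]
By hypothesis the right hand side is bounded above in $j$ for some open $O\subset\Delta_1\cap W$. Hence $\|b_j\|\leq C^{j+1}$ everywhere. Since $s(y)\neq0$, the section $\hat e$ converges at $y$.

\emph{Singular points.} Let $y$ be any point of $\Delta$. Extend a local equation $\sigma$ of $\Delta$ to a system of parameters $(\sigma,z_1,\dots,z_{n-1})$ at $y$. This defines a finite map $\pi$ from a neighbourhood of $y$ to a polydisc. As $Y$ is Cohen--Macaulay, we may assume that $\pi_\star P$ is free, with basis $g_1,\dots,g_d$. Then
\[
\hat e=\sum_{i=1}^d g_i\sum_{j\geq0}c_{ij}(z)\,\sigma^j,
\]
with the $c_{ij}$ holomorphic on a fixed polydisc. The singular locus of $\Delta$ maps to a proper analytic subset $\Sigma$ of this polydisc. By the first part, the inner series converge near $(0,z)$ for every $z\notin\Sigma$.

After a linear change of $z$, there are $\epsilon,\epsilon'>0$ such that $\Sigma$ misses the compact set given by $|z_1|=\epsilon$ and $|z_l|\leq\epsilon'$ for $l>1$. On this set we have a uniform bound $|c_{ij}|\leq C^{j+1}$. The maximum principle in $z_1$ gives the same bound near $z=0$, so $\hat e$ converges at $y$.
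\end{proof}

\subsection{Families of anticanonical pairs}

\begin{proposition}\label{prop:family}
Let $f\colon Y\to T$ be a morphism from a Cohen--Macaulay projective variety to a projective manifold. Let $\Delta\subset Y$ be an effective Cartier divisor, flat over $T$, whose fibres are semistable genus one curves. Assume the following.
\begin{enumerate}[(1)]
\item We have $\cO_\Delta(\Delta)\cong\cU\otimes f^\star M$, where $M$ is a line bundle on $T$, and $\cU$ is unitary and is not torsion on any fibre.
\item For general $s\in T$, the pair $(Y_s,\Delta_s)$ is an anticanonical pair.
\end{enumerate}
Then $\cO_Y(\Delta)\otimes f^\star M^{-1}$ is unitary near $\Delta$.
\end{proposition}
\begin{proof}
Extend $\cU$ to a unitary bundle on a neighbourhood which retracts onto $\Delta$, and put
\[
P=\cO_Y(\Delta)\otimes f^\star M^{-1}\otimes\cU^{-1}.
\]
Fix a nowhere vanishing section $e_0$ of $P|_\Delta$. It suffices to extend $e_0$ to a neighbourhood of $\Delta$.

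For $j\geq1$ the bundle $\cO_\Delta(-j\Delta)$ has no cohomology on any fibre, and hence none on $\Delta$. Thus $e_0$ extends uniquely to a formal section $\hat e$. For the same reason, $e_0|_{\Delta_s}$ has only one extension to a formal section of $P|_{Y_s}$.

Let $s$ be as in (2). By Proposition \ref{prop:surface}, the bundle $P|_{Y_s}$ is unitary near $\Delta_s$. It is trivial on $\Delta_s$, so its local system is trivial on $\Delta_s$ and on a neighbourhood. Therefore $e_0|_{\Delta_s}$ extends holomorphically within $Y_s$. By uniqueness, $\hat e|_{Y_s}$ converges everywhere on $\Delta_s$.

The divisor $\Delta$ is reduced and each of its components dominates $T$. At a general point of a component, choose local coordinates $(s,z,\sigma)$ on $Y$ with $f=s$ and $\Delta=\{\sigma=0\}$. Write $\hat e=\sum_jc_j(s,z)\sigma^j$ in a local frame. For small $\epsilon$, the closed sets
\[
\{s:|c_j(s,z)|\leq l^{j+1}\text{ for all }j\geq0\text{ and }|z|\leq\epsilon\},\qquad l=1,2,\dots
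\]
cover a small ball in $T$, by the previous paragraph. By Baire's theorem one of them has an interior point. So $\hat e$ converges at some point of the component, and Lemma \ref{lem:propagate} completes the proof.
\end{proof}

\section{Completing the proof of Theorem \ref{thm:A}}
We now combine Propositions \ref{prop:structure}, \ref{prop:normal} and \ref{prop:family}.

\subsection{Rationally connected threefolds}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Assume (a). Pulling back the metric shows that $\cO_{F_t}(G)$ is semipositive, so it is unitary near $G$ by Lemma \ref{lem:converse}. By Lemma \ref{lem:extend}, the bundle $\cO_S(G_S)$ is unitary near $G_S$. It is then semipositive by Lemma \ref{lem:glue}, and (b) follows from Proposition \ref{prop:S}(2).

Let $X^+$ be the model given by Lemma \ref{lem:flop}. It has the same anticanonical surface as $X$. Proposition \ref{prop:structure}(3), applied to $X^+$, shows that (b) implies (c).

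Assume (c), and use the notation of Section \ref{sec:fibration} for $X^+$. Propositions \ref{prop:structure} and \ref{prop:normal} verify the hypotheses of Proposition \ref{prop:family}. We learn that
\[
L=\cO_Y(\Delta)\otimes f^\star\cO(-a)
\]
is unitary near $\Delta$. By Proposition \ref{prop:structure}(2) there are two cases.

\emph{The divisor $A$ is empty.} Then no flop took place, so $X=X^+$ and $D\sim2H$. We have $\Delta=Z\times\PP^1$ and $\cO_Y(\Delta)\cong p^\star\cO(H)\otimes f^\star\cO(-1)$. Taking degrees on $\{z\}\times\PP^1$ gives $a=-1$, so $L\cong p^\star\cO(H)$. By Lemma \ref{lem:extend}, the bundle $\cO_X(H)$ is unitary near $Z=B$. Lemma \ref{lem:glue} gives (a).

\emph{The curve $Z$ is empty.} Then $Y=X^+$ and $\Delta=A$ is the anticanonical base locus. We have
\[
-K_{X^+}\cong L\otimes f^\star\cO(a+2).
\]
Nefness on a horizontal curve in $A$ gives $a+2\geq0$. Using the Fubini--Study metric on the second factor, we obtain a smooth semipositive metric on $-K_{X^+}$ near $A$. If $X=X^+$, we conclude by Lemma \ref{lem:glue}.

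Otherwise let $C^+\subset A$ be a curve produced by the last flop. Then
\[
0=-K_{X^+}\cdot C^+=(a+2)\,H\cdot C^+,
\]
so $a=-2$ and $-K_{X^+}$ is itself unitary near its base locus. By Lemma \ref{lem:flop}, each flop only modifies curves inside the anticanonical base locus, on both sides. Lemma \ref{lem:extend} therefore carries this property back through the flops. So $-K_X$ is unitary near $B$, and Lemma \ref{lem:glue} gives (a).
\end{proof}

\begin{remark}
The values $a=0,-1,-2$ all occur with $Z$ empty. For $a=0$, take the product of $\PP^1$ with a nine point blow-up. For $a=-1$, blow up the smooth base curve in an eight point blow-up of $\PP^3$. For $a=-2$, pull this last fibration back along a double cover of $\PP^1$ branched at two general points.
\end{remark}

\subsection{Compact K\"ahler threefolds}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Suppose $X$ has a K\"ahler metric of non-negative Ricci curvature. By \cite{CDP}, its universal cover splits holomorphically and isometrically as $M\times W$. Here $M$ is Ricci-flat, and $W$ is compact and rationally connected with $-K_W$ semipositive. Deck transformations respect this splitting and act on $W$ through its compact group of holomorphic isometries. If $\dim M>0$ we are in case (3). Otherwise $X$ is rationally connected and $-K_X$ is nef, so Theorem \ref{thm:A} places us in case (1) or (2).

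Conversely, $-K_X$ is semipositive in case (1), and in case (2) by Theorem \ref{thm:A}. In case (3), average the weight of a semipositive metric on $-K_W$ over the compact group. Its product with the metric induced on $-K_M$ is semipositive and descends to $X$. In each case Yau's theorem supplies the K\"ahler metric.
\end{proof}

\subsection{Blow-ups of del Pezzo manifolds}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By ampleness and adjunction, $Z$ is a semistable genus one curve. Let $X$ be the blow-up, with exceptional divisors $E_i$, and put $L=L_V-\sum_iE_i$. Then $-K_X=(n-1)L$. The given sections induce $n-1$ sections of $L$ whose zero scheme is the strict transform of $Z$, which we identify with $Z$. We have $L|_Z\cong N$, so $L$ is nef and $L^n=0$.

Let $Y\subset X\times\PP^{n-2}$ be the blow-up of $X$ along $Z$, with projections $p$ and $f$. It is a local complete intersection. Its exceptional divisor is $\Delta=Z\times\PP^{n-2}$, and
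\[
p^\star L\cong\cO_Y(\Delta)\otimes f^\star\cO(1).
\]
The curve $Z$ has embedding dimension at most two and finitely many singular points. So $n-2$ general combinations of the given sections cut out a smooth del Pezzo surface in $V$. The corresponding fibre $Y_s$ is its blow-up at the points $p_i$. Hence $(Y_s,Z)$ is an anticanonical pair with normal bundle $N$.

If $L$ is semipositive, Lemma \ref{lem:converse} on $Y_s$ shows that $N$ is unitary. Conversely, suppose $N$ is unitary and not torsion. By Proposition \ref{prop:family}, the bundle $p^\star L$ is unitary near $\Delta$. Lemmas \ref{lem:extend} and \ref{lem:glue} show that $L$ is semipositive.

Finally suppose $N$ has finite order $m$. By Lemma \ref{lem:torsion}, the sheaf $f_\star\cO_Y(m\Delta)$ has rank at least two. For large $j$ the sections of $\cO_Y(m\Delta)\otimes f^\star\cO(j)$ therefore define a map whose image has dimension at least $n-1$. This sheaf embeds in $p^\star L^j$, so $\kappa(L)\geq n-1\geq\nu(L)$. By Theorem \ref{thm:known}(2), the bundle $-K_X$ is semiample, and hence semipositive.
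\end{proof}

\end{document}
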